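\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\Lie}{\mathscr{L}}
\newcommand{\cg}{\check{g}}
\newcommand{\cn}{\check{\nabla}}
\newcommand{\cD}{\check{\Delta}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Steady Solitons on Line Bundles over Shrinking Solitons]{Steady Ricci Solitons on Line Bundles over Compact Shrinking Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complex line bundle over every closed gradient shrinking Ricci soliton carries a one-parameter family of complete $U(1)$-invariant gradient steady Ricci solitons. The base need not be K\"ahler or Einstein, and the Chern class is arbitrary. These solitons have cigar-paraboloid ends, and the shrinking solitons are exactly the metrics that occur as cross-sections of such ends.
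\end{abstract}

\maketitle

\section{Introduction}

A \textit{steady Ricci soliton} is a Riemannian manifold $(M,G)$ with a vector field $V$ such that
\begin{equation}\label{steady}
\sE(G,V):=\Lie_VG-2Rc(G)=0 .
\end{equation}
It is \textit{gradient} if $V=\nabla h$ for a function $h$. In that case $S+|\nabla h|^2$ is constant, where $S$ is the scalar curvature, and we call the soliton \textit{normalized} if the constant is $1$. A closed manifold $(B,\cg)$ is a \textit{gradient shrinking soliton} if, after scaling,
\begin{equation}\label{shrinker}
\check{Rc}+\cn^2\phi=\tfrac12\cg
\end{equation}
for some function $\phi$. Einstein manifolds of positive scalar curvature are the case $\phi=0$.

The simplest nonflat steady soliton is Hamilton's cigar on $\C$, and many others live on complex line bundles. Cao \cite{Cao} and Dancer and Wang \cite{DW} found K\"ahler examples, and Ivey \cite{Ivey} found non-K\"ahler ones on trivial bundles over positive Einstein manifolds. Stolarski \cite{Sto} obtained a one-parameter family on $E\to B$ when $B$ is Fano K\"ahler-Einstein and $c_1(E)$ is a rational multiple of $c_1(B)$; see also Appleton \cite{App} and Wink \cite{Wink1}. Wink \cite{Wink2} extended this to products of Fano K\"ahler-Einstein manifolds, with $c_1(E)$ a rational combination of the Chern classes of the factors, and to products of the bundles in \cite{Sto} with a positive Einstein manifold. Chi \cite{Chi} treated homogeneous non-K\"ahler metrics on $\mathbb{CP}^{2m+1}$. Within the ansatz of \cite{Sto,App}, Deng and Wang \cite{DeW} have determined exactly which solutions are complete; see also Law \cite{Law}.

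All of these works reduce \eqref{steady} to ordinary differential equations, and their hypotheses on the base and the Chern class are what make the reduction possible. Constructions by the complex Monge-Amp\`ere equation, such as that of Conlon and Deruelle \cite{CD}, need no such reduction but require a Calabi-Yau condition on the total space. Here we remove the K\"ahler hypothesis, the Einstein hypothesis and the hypothesis on the Chern class.

Let $P$ be the circle bundle of $E$. We say that a $U(1)$-invariant metric $G$ on $E$ has a \textit{cigar-paraboloid end with cross-section} $(B,\cg)$ if, under an equivariant identification of the complement of a compact set with $(\tau_0,\infty)\times P$,
\begin{equation}\label{end}
|G-G_0|+\tau|\nabla(G-G_0)|+\tau|\nabla^2(G-G_0)|\to0\qquad\text{as }\tau\to\infty .
\end{equation}
Here $G_0=d\tau^2+\ell^2\eta^2+\tau\cg$ for some $\ell>0$ and some connection form $\eta$, and norms and derivatives are those of $G_0$.

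\begin{thm}\label{main}
Let $(B,\cg)$ be a closed connected manifold of dimension $d\ge2$ satisfying \eqref{shrinker}, and let $E$ be the total space of any complex line bundle over $B$. Then $E$ carries a continuous family $G_\Lambda$, $\Lambda\ge\Lambda_0$, of smooth complete $U(1)$-invariant normalized gradient steady Ricci solitons. Each has maximum scalar curvature $1$ and a cigar-paraboloid end with cross-section $(B,\cg)$. The family contains a subfamily, indexed by a half-line, of pairwise non-homothetic solitons.
\end{thm}

For solitons with this type of end, the remaining hypothesis cannot be weakened.

\begin{thm}\label{iff}
Let $E$ be a complex line bundle over a closed connected Riemannian manifold $(B,\cg)$ of dimension $d\ge2$. Then $E$ carries a complete $U(1)$-invariant normalized gradient steady soliton having a cigar-paraboloid end with cross-section $(B,\cg)$ if and only if $\cg$ satisfies \eqref{shrinker} for some $\phi$.
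\end{thm}

Theorem \ref{main} applies, for example, to all line bundles over K\"ahler-Einstein del Pezzo surfaces, compact K\"ahler-Ricci shrinkers and Sasaki-Einstein manifolds. It also extends to non-orientable plane bundles (Corollary \ref{plane}). The necessity in Theorem \ref{iff} is the easy direction, and is analogous to a result of Deng and Zhu \cite{DZ} on the level sets of noncollapsed steady solitons.

The paper is arranged as follows. Section 2 fixes notation and a gauge. Section 3 constructs exact solitons near infinity. Section 4 closes them off with cigars whose tips lie along a graph over $B$. Section 5 perturbs the result to a soliton. The linearized operator has an approximate kernel of infinite dimension, which comes from moving the tips, and the corresponding obstruction is removed by the ground state of a Schr\"odinger operator on $B$. Section 6 proves Theorem \ref{iff} and describes the solitons further. Curvature computations are in the appendix.

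Several ideas come from other problems. Closing off an end with a two-dimensional model is familiar from Anderson's Dehn filling \cite{And}. An effective equation for the position of a family of cigar tips appears formally in the large dimension limit of black holes \cite{ESSTT}. Solving a gauged soliton equation in weighted spaces and recovering the gradient property afterwards follows the treatment of expanding solitons in \cite{Der,BC}.

\section{Setup}

Assume \eqref{shrinker}. Checked symbols refer to $\cg$, and $\Delta_\phi=\cD-\cn_{\cn\phi}$. The function $\Delta_\phi\phi+\phi$ is constant on a shrinking soliton, so after adding a constant to $\phi$,
\begin{equation}\label{phi}
\Delta_\phi\phi=-\phi,\qquad \check S+\cD\phi=\tfrac d2 .
\end{equation}

Fix a Hermitian norm $r$ on $E$. Let $B_0$ be the zero section, $P=\{r=1\}$, and $K$ the generator of the $U(1)$ action, with period $2\pi$. By Hodge theory for the measure $e^{-\phi}dv$, there is a connection form $\eta$ on $P$, with $\eta(K)=1$, whose curvature $\Omega=d\eta$ satisfies
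\begin{equation}\label{harm}
\cn_j(e^{-\phi}\Omega_{ij})=0 .
\end{equation}
All tensors on $E$ and on $\R\times P$ are assumed $U(1)$-invariant. Covariant tensors on $B$ are pulled back, vector fields on $B$ are lifted horizontally, and checked derivatives of functions on $E$ are taken at fixed $r$. With $|\Omega|^2=\sum_{i,j}\Omega_{ij}^2$, put
\begin{equation}\label{H}
\psi=(1-\Delta_\phi)^{-1}|\Omega|^2,\qquad H=-4\cD+\check S-2\psi .
\end{equation}
Let $\nu$ be the lowest eigenvalue of $H$, and let $w>0$ be the eigenfunction for which $\xi_0:=\phi+2\log w$ has mean zero.

We use DeTurck's gauge. Given a pair $(G,V)$ and a small symmetric tensor $k$, let $W(k)^c=(G+k)^{ab}\big(\Gamma(G+k)-\Gamma(G)\big)^c_{ab}$. By the standard computation \cite[Lemma 2.1]{Shi},
\begin{equation}\label{deturck}
\sE\big(G+k,V+W(k)\big)=\sE(G,V)+Lk+Q(k),
\end{equation}
where
\begin{align*}
(Lk)_{ab}&=Dk_{ab}+2R_{acbe}k_{ce}+(\nabla_aV_c-R_{ac})k_{cb}+(\nabla_bV_c-R_{bc})k_{ca},\\
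D&=\Delta+\nabla_V,\qquad Q(k)=k*\nabla^2k+\nabla k*\nabla k+Rm*k*k .
\end{align*}
Here $R_{acbc}=R_{ab}$, and $*$ denotes contractions whose coefficients are smooth functions of $k$. In particular the derivative of $\sE$ at $(G,V)$ is
\begin{equation}\label{deriv}
\sE'(k,Z)=Lk+\Lie_{Z-W'(k)}G,\qquad W'(k)=\dv k-\tfrac12\nabla\tr k .
\end{equation}

\begin{lem}\label{mp}
On a compact manifold with boundary, let $A$ be a bundle endomorphism and let $\beta,\beta'$ be positive functions with $D\beta+|A|\beta\le-\beta'$. If $|Dk+Ak|\le\beta'$, and $|k|\le\beta$ on the boundary, then $|k|\le\beta$. The Dirichlet problem for $D+A$ is uniquely solvable.
\end{lem}

\begin{proof}
If $|k|/\beta$ has an interior maximum $c>1$, then at that point
\[
-\beta'-|A||k|\le D|k|\le cD\beta\le-c\beta'-|A||k|,
\]
which is impossible. The Dirichlet problem is therefore injective, and it has index zero.
\end{proof}

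\section{Solitons Near Infinity}

For $\ell\in[1,3]$ consider, on $[1,\infty)\times P$,
\[
G_0=d\tau^2+\ell^2\eta^2+\tau\cg,\qquad V_0=\Big(1-\frac\phi\tau\Big)\partial_\tau-\frac1\tau\cn\phi .
\]
We use the orthonormal frame $e_0=\partial_\tau$, $e_1=K/\ell$, $e_i=\tau^{-1/2}\check e_i$, where $\check e_2,\dots,\check e_{d+1}$ is a local orthonormal frame of $B$. It identifies invariant tensors with $\tau$-dependent sections of tensor powers of $\R^2\oplus TB$ over $B$.

\begin{prop}\label{ends}
There is $\tau_1$ such that, for each $\ell\in[1,3]$, the manifold $[\tau_1,\infty)\times P$ carries a smooth solution $(G^\ell,V^\ell)$ of \eqref{steady} with
\[
G^\ell=G_0+\tau^{-1}(q_0+q_1\log\tau)+O(\tau^{-7/5}),\qquad V^\ell=V_0+O(\tau^{-7/5}).
\]
The sections $q_0,q_1$ are independent of $\tau$, depend smoothly on $\ell$, and satisfy
\begin{equation}\label{q0}
q_0(e_0,e_0)+q_0(e_1,e_1)=\phi-\frac d2-\frac{\ell^2}2\psi,\qquad q_1(e_0,e_0)=q_1(e_1,e_1)=0 .
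\end{equation}
The error bounds also hold for all covariant derivatives of the errors and for their Lipschitz constants in $\ell$.
\end{prop}

\begin{proof}
\textit{Step 1: a formal solution.} Say that a tensor has \textit{order} $a\in\frac12\mathbb Z$ if it has an asymptotic expansion $\sum_{j\ge2a}\tau^{-j/2}y_j(\log\tau)$ that may be differentiated termwise. The $y_j$ are to be polynomials whose coefficients are smooth sections over $B$, depending smoothly on $\ell$. The appendix shows the following for $(G_0,V_0)$.
\begin{enumerate}
\item $\nabla$ raises the order by $\frac12$, and $Rm$ and $\nabla V_0$ have order $1$.
\item $L=\partial_\tau+\tau^{-1}\mathcal A$, up to terms that raise the order by $\frac32$. Here $\mathcal A=\Delta_\phi+2\check{Rm}$, and the curvature term acts only on the $TB\otimes TB$ block.
\item $\sE(G_0,V_0)=\tau^{-2}y_*$, where $y_*$ is independent of $\tau$, $y_*(e_0,e_0)=2\phi-\frac d2$, and $y_*(e_1,e_1)=-\frac12\ell^2|\Omega|^2$.
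\end{enumerate}
Write $\mathscr F(k)=\sE(G_0+k,V_0+W(k))$. Suppose that $k$ has order $1$ and that $\mathscr F(k)$ begins with $\tau^{-a-1}y(\log\tau)$, where $a\ge1$. The operator $\mathcal A$ is elliptic, self-adjoint in $L^2(e^{-\phi}dv)$, and independent of $\ell$. So
\[
q'+(\mathcal A-a)q=-y
\]
has a unique polynomial solution with $q(0)\perp\ker(\mathcal A-a)$. Indeed, one integrates on the kernel and takes $q=-\sum_j(-1)^j(\mathcal A-a)^{-j-1}y^{(j)}$ on its complement. Let $k'=\tau^{-a}q(\log\tau)$. By (1), $Q(k+k')-Q(k)$ has order $a+2$. By (2), $\mathscr F(k+k')$ then has order $a+\frac32$.

Starting from $k=0$ and $a=1$, we can thus make the order of $\mathscr F(k)$ as large as we like. The first step gives $q=q_0+q_1\log\tau$. On the $\R^2\otimes\R^2$ block, $\mathcal A=\Delta_\phi\le0$, so there $q_1=0$ and $q_0=(1-\Delta_\phi)^{-1}y_*$. With \eqref{phi} this gives \eqref{q0}. The later terms of $k$, and also $W(k)$, have order $\frac32$.

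\textit{Step 2: an exact solution.} Choose $c\ge1$ such that $|L-D|\le(c-1)/\tau$ for $(G_0,V_0)$ and all $\ell$, and put $\gamma=c+4$. Stop Step 1 at a pair $(G_1,V_1)$ with $\sE(G_1,V_1)=O(\tau^{-\gamma-2})$. From now on $D,L,Q,W$ refer to this pair. The operator $L-D$ has changed by a term of order $\frac32$. Hence, for $\tau_0$ large and $\tau\ge\tau_0$,
\[
|L-D|\le \frac c\tau,\qquad D\tau^{-s}+\frac c\tau\,\tau^{-s}\le-\tau^{-s-1}\quad(\gamma-2\le s\le\gamma).
\]
Let $\|k\|_{j,s}$ be the supremum over $[\tau_0,\infty)\times P$ of $\tau^s$ times the $C^{j,1/2}$ norm of $k$ on unit balls. The geometry is uniformly bounded. Apply Lemma \ref{mp} on an exhaustion, followed by Schauder estimates. For $s\in\{\gamma-1,\gamma\}$, this gives a solution of $Lk=y$ vanishing at $\tau_0$ with
\begin{equation}\label{outer}
\|k\|_{2,s}\le C\|y\|_{0,s+1},
\end{equation}
where $C$ is independent of $\tau_0$ and $\ell$. Comparison with $\epsilon\tau^{1-s}$ shows that it is the only such solution that is $O(\tau^{-s})$.

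We have $\|\sE(G_1,V_1)\|_{0,\gamma+1}\le C/\tau_0$. On the unit ball of $\|\cdot\|_{2,\gamma}$,
\[
\|Q(k)-Q(k')\|_{0,s+1}\le C\tau_0^{1-\gamma}\|k-k'\|_{2,s}.
\]
For large $\tau_0$, the contraction principle therefore gives a unique $k_\ell$ in that ball which vanishes at $\tau_0$ and solves $Lk+Q(k)=-\sE(G_1,V_1)$. The coefficients of this equation are Lipschitz in $\ell$, so
\[
\|L(k_\ell-k_{\ell'})\|_{0,\gamma}\le C|\ell-\ell'|+C\tau_0^{1-\gamma}\|k_\ell-k_{\ell'}\|_{2,\gamma-1}.
\]
Then \eqref{outer} gives $\|k_\ell-k_{\ell'}\|_{2,\gamma-1}\le C|\ell-\ell'|$. Interior estimates extend both bounds to all derivatives on $\tau\ge\tau_1:=\tau_0+1$. Set $G^\ell=G_1+k_\ell$ and $V^\ell=V_1+W(k_\ell)$.
\end{proof}

By (1), $G^\ell$ satisfies \eqref{end}. Moreover, for $(G^\ell,V^\ell)$,
\begin{equation}\label{far}
|Rm|+|\nabla V^\ell|+|D\tau-1|+\big||\nabla\tau|-1\big|+|V^\ell-\nabla\tau|=O(\tau^{-1/2}),
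\end{equation}
and the same bound holds for the derivatives of $Rm$ and $\nabla V^\ell$.

\section{Approximate Solitons}

Put $\delta=\frac1{20}$. Let $\Lambda$ be large, and let $(\xi,\mu)\in C^\infty(B)\times\R$ range over a fixed bounded subset of $C^{2,\delta}(B,\cg)\times\R$. On $E$ define
\[
\sigma=\log(1+r^2),\quad \tau=\Lambda+\sigma,\quad f=\log(e^\xi+r^2),\quad \kappa=e^{\xi-f},\quad X=\tfrac12r\partial_r ,
\]
and $g_F=4e^{-f}(dr^2+r^2\eta^2)$. The function $\tau$ identifies $E\setminus B_0$ with $(\Lambda,\infty)\times P$. On each fiber, $g_F$ is a cigar with scalar curvature $\kappa$ and circumference $4\pi$ at infinity. Marking operations along the fiber by $F$, we have
\begin{equation}\label{cigar}
\begin{gathered}
\nabla^Ff=X,\qquad \dv_FX=\kappa,\qquad |X|^2=1-\kappa,\\
\int\kappa\,dA=4\pi,\qquad\int\kappa(1-\kappa)\,dA=2\pi .
\end{gathered}
\end{equation}
Let
\begin{align*}
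G_\xi&=g_F+\tau\cg, & V_\xi&=X+\tau^{-1}\cn(f-\phi),\\
G_\infty&=d\tau^2+4\eta^2+\tau\cg, & V_\infty&=\partial_\tau-\tau^{-1}\cn\phi .
\end{align*}
Fix a cutoff $\chi(r)$ equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. The approximate soliton is
\[
\bar G=G_\xi+\chi(G^\ell-G_\infty),\qquad \bar V=V_\xi+\chi(V^\ell-V_\infty),\qquad \ell=2+\frac\mu\Lambda .
\]

We measure tensors with the metric $G_\xi$ for $\xi=0$, whose geometry is bounded uniformly in $\Lambda$. In this section and the next, $O(\cdot)$ refers to H\"older norms on unit balls: $C^{2,\delta}$ for metrics, $C^{1,\delta}$ for vector fields, and $C^{0,\delta}$ for $\sE$ and for coefficients of operators. The constants are independent of $\Lambda,\xi,\mu$. \textit{Each such estimate also bounds the Lipschitz constant of the error as a function of $(\xi,\mu)\in C^{2,\delta}\times\R$.} The Lipschitz bounds come from the same computations, because each error is obtained by smooth operations from explicit expressions and from the errors in Proposition \ref{ends}.

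Since $G_\xi-G_\infty$ and $V_\xi-V_\infty$ are $O(e^{-\sigma})$ for $r\ge1$,
\begin{equation}\label{out}
\bar G=G^\ell+O(e^{-\sigma}),\qquad\bar V=V^\ell+O(e^{-\sigma})\qquad\text{on }\{r\ge2\}.
\end{equation}
For $p\in B$, take normal coordinates $x$ of $\Lambda\cg$ at $p$, and trivialize $E$ by radial parallel transport, with fiber coordinate $z=re^{i\theta}$. The \textit{model} is the steady soliton $(G_p,X)$ on $\C\times\R^d$, where $G_p=g_F|_p+dx^2$. For bounded $x$ we have $\xi=\xi(p)+O(\Lambda^{-1/2})$, $\Lambda\cg=dx^2+O(\Lambda^{-1})$, and $\eta=d\theta+O(\Lambda^{-1})$. Hence
\begin{equation}\label{in}
\bar G=G_p+O(\Lambda^{-1/2}),\qquad\bar V=X+O(\Lambda^{-1/2})\qquad\text{on }\{\sigma\le\sqrt\Lambda\},
\end{equation}
and the same holds for $(G_\xi,V_\xi)$. Let $L_p$ be the operator $L$ of the model. Writing $k_F$ for the vertical block of $k$ and $u=\tr_Fk$ for its trace,
\begin{equation}\label{Lp}
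L_pk=Dk+\kappa(ug_F-k_F),\qquad \tr_FL_pk=\dv_F(\nabla^Fu+uX)+\Delta_xu .
\end{equation}

Let $\mathbb V^j$ be the Banach space of invariant symmetric $2$-tensors on $E$ whose norm $\|k\|_j$ is the supremum of $e^{\delta\sigma}$ times the $C^{j,\delta}$ norm on unit balls. Let $|b|_j$ be the $C^{j,\delta}$ norm of a function on $(B,\Lambda\cg)$. Define
\[
\Pi k=\frac1{8\pi}\int_{\mathrm{fiber}}\tr_Fk\,dA .
\]
The integrand is conformally invariant, so $\Pi$ does not depend on $\xi$. By \eqref{cigar}, $\Pi(\kappa g_F)=1$. Converting horizontal derivatives from $\tau\cg$ to $\Lambda\cg$ costs only powers of $\tau/\Lambda\le1+\sigma$, so $|\Pi k|_j\le C\|k\|_j$ for $j\le2$.

\begin{prop}\label{error}
We have $\|\sE(\bar G,\bar V)\|_0=O(\Lambda^{-5/6})$ and
\[
\big|\Pi\sE(\bar G,\bar V)-\Lambda^{-1}T(\xi,\mu)\big|_0=O(\Lambda^{-4/3}),
\]
where
\[
T(\xi,\mu)=\frac\mu2+\frac d4-\frac\phi2-\psi-\Delta_\phi\xi-\frac12|\cn\xi|^2 .
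\]
\end{prop}

\begin{proof}
By \eqref{out}, $\sE(\bar G,\bar V)=O(e^{-\sigma})$. The region $\sigma\ge2\log\Lambda$ therefore contributes at most $O(\Lambda^{-2+2\delta})$ to either estimate. We work from now on in $N=\{\sigma\le2\log\Lambda\}$, whose fibers have area $O(\log\Lambda)$.

The appendix shows that $\sE(G_\xi,V_\xi)=O(\Lambda^{-1})$ on $N$, and that
\begin{equation}\label{Exi}
\tr_F\sE(G_\xi,V_\xi)=\Lambda^{-1}\big(d\cdot\Delta_F\sigma-2\Delta_\phi f\big)+O(\Lambda^{-3/2}).
\end{equation}
Here $\Delta_\phi f=\kappa\Delta_\phi\xi+\kappa(1-\kappa)|\cn\xi|^2$. The flux of $\nabla^F\sigma$ through the boundary of a fiber of $N$ is $4\pi+O(\Lambda^{-2})$. By \eqref{cigar}, the contribution of $\sE(G_\xi,V_\xi)$ to $\Lambda\Pi\sE(\bar G,\bar V)$ is
\begin{equation}\label{c1}
\frac d2-\Delta_\phi\xi-\frac12|\cn\xi|^2+O(\Lambda^{-1/3}).
\end{equation}

In the chart at $p$, Proposition \ref{ends} gives
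\begin{align*}
\bar G-G_\xi&=\Lambda^{-1}k_1+O(\Lambda^{-7/5}), & k_1&=\chi\,(4\mu\,d\theta^2+q_0+q_1\log\Lambda),\\
\bar V-V_\xi&=\Lambda^{-1}Z_1+O(\Lambda^{-7/5}), & Z_1&=-\chi\,\phi(p)\,\partial_\sigma .
\end{align*}
In $k_1$, the sections $q_0,q_1$ are frozen at $p$ and at $\ell=2$, so they have constant coefficients in the coframe $d\sigma,2d\theta,dx^i$. By Taylor's formula and \eqref{in},
\[
\sE(\bar G,\bar V)=\sE(G_\xi,V_\xi)+\Lambda^{-1}\sE_p'(k_1,Z_1)+O(\Lambda^{-7/5}),
\]
where $\sE'_p$ is the derivative \eqref{deriv} at the model. Thus $\sE(\bar G,\bar V)=O(\Lambda^{-1}\log\Lambda)$ on $N$. Since $e^{\delta\sigma}\le\Lambda^{1/10}$ there, the first estimate follows.

The tensor $k_1$ is independent of $x$. With $u=\tr_Fk_1$, equations \eqref{deriv} and \eqref{Lp} give
\[
\tr_F\sE'_p(k_1,Z_1)=\dv_F\big(\nabla^Fu+uX+2Z_1-2W'(k_1)^{\mathrm{vert}}\big).
\]
The coframe above is parallel and orthonormal for $G_p$ up to $O(e^{-\sigma})$. On $\partial N$, therefore, $\nabla k_1=O(\Lambda^{-2}\log\Lambda)$, and by \eqref{q0} $u=\mu+\phi-\frac d2-2\psi$ up to the same error. By the divergence theorem, this term contributes
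\begin{equation}\label{c2}
\frac12\Big(\mu+\phi-\frac d2-2\psi\Big)-\phi+O(\Lambda^{-1/3})
\end{equation}
to $\Lambda\Pi\sE(\bar G,\bar V)$. We have used that $\phi$ and $\psi$ differ from their values at $p$ by $O(\Lambda^{-1/2})$ in the chart. The sum of \eqref{c1} and \eqref{c2} is $T(\xi,\mu)+O(\Lambda^{-1/3})$.
\end{proof}

\begin{lem}\label{tip}
We have $T(\xi_0,-\nu)=0$. The derivative of $T$ at $(\xi_0,-\nu)$ is an isomorphism from $\{\xi\in C^{2,\delta}(B):\int\xi\,dv=0\}\times\R$ onto $C^{0,\delta}(B)$.
\end{lem}

\begin{proof}
For $v=e^{(\xi-\phi)/2}$, the identities \eqref{phi} give $2v\,T(\xi,\mu)=(H+\mu)v$. This proves the first claim. The derivative is $(\dot\xi,\dot\mu)\mapsto\frac12\dot\mu-w^{-2}\dv(w^2\cn\dot\xi)$, which is invertible on the stated spaces.
\end{proof}

\section{Existence}

In this section $D,L,Q,W$ refer to $(\bar G,\bar V)$ unless we say otherwise. The tensor $\kappa g_F=\Lie_Xg_F$ lies in the kernel of $L_p$, so we work with
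\[
\hat Lk=Lk-(\Pi k)\,\kappa g_F .
\]

\begin{lem}\label{liouville}
Let $k$ be an invariant symmetric tensor on the model $\C\times\R^d$ such that $e^{\delta\sigma}k$ is bounded in $C^{2,\delta}$. If $L_pk=(\Pi k)\kappa g_F$, then $k=0$.
\end{lem}

\begin{proof}
By \eqref{Lp}, $\Pi L_pk=\Delta_x\Pi k$. So $\Pi k$ is a bounded solution of $\Delta_x\Pi k=\Pi k$ on $\R^d$, and it vanishes. Hence $L_pk=0$.

Write $k=k'+\frac12ug_F$ with $u=\tr_Fk$. This splitting is parallel, and \eqref{Lp} gives $Dk'=\kappa k'_F$. Therefore $D|k'|^2\ge0$.

On the cigar write $g_F=ds^2+\rho(s)^2d\theta^2$. Let $m(s,x)$ be the integral of $u$ over the disc of radius $s$, so that $m_s=2\pi\rho u$. Integrating the second equation of \eqref{Lp} over this disc gives
\[
m_{ss}+\Big(f_s-\frac{\rho_s}\rho\Big)m_s+\Delta_xm=0\qquad(s>0).
\]
As $s\to0$, $m$ tends to zero uniformly in $x$. Since $\Pi k=0$, it also does so as $s\to\infty$. Likewise $|k'|^2\to0$ uniformly as $s\to\infty$.

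Suppose that one of $|k'|^2$, $m$, $-m$ has positive supremum. Translate $k$ in $x$ and pass to a $C^2_{loc}$ limit. We obtain a solution of the same kind for which this supremum is attained. This contradicts the strong maximum principle. Thus $k'=0$ and $m=0$, and so $k=0$.
\end{proof}

\begin{prop}\label{inverse}
For large $\Lambda$, the operator $\hat L:\mathbb V^2\to\mathbb V^0$ is invertible. Its inverse is bounded independently of $\Lambda,\xi,\mu$.
\end{prop}

\begin{proof}
Use \eqref{cigar} and \eqref{in} where $\sigma\le\sqrt\Lambda$, and use \eqref{far} and \eqref{out} elsewhere. We find that on all of $E$
\begin{equation}\label{Df}
Df=1+O(\tau^{-1/2}),\quad|\nabla f|^2\le1+C\tau^{-1/2},\quad L-D=O(e^{-\sigma}+\tau^{-1/2}).
\end{equation}
Thus $De^{-\delta f}\le-\frac\delta2e^{-\delta f}$ for large $\Lambda$. Also $f-\sigma$ is bounded, and $D$ is injective on tensors that tend to zero at infinity, by the maximum principle. Lemma \ref{mp} on an exhaustion, together with Schauder estimates, shows that $D:\mathbb V^2\to\mathbb V^0$ has a uniformly bounded inverse.

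By \eqref{Df} and the decay of $\kappa$, the operator $\hat L-D:\mathbb V^2\to\mathbb V^0$ is compact. So $\hat L$ has index zero, and it suffices to prove a uniform estimate $\|k\|_2\le C\|\hat Lk\|_0$.

If there is no such estimate, there are $\Lambda_n\to\infty$, parameters $(\xi_n,\mu_n)$, and tensors $k_n$ with $\|k_n\|_2=1$ and $\|\hat Lk_n\|_0\to0$. For every $R$,
\[
1\le C\|Dk_n\|_0\le C\|\hat Lk_n\|_0+C\big(e^{-\delta R/2}+\Lambda_n^{-1/2}\big)+C_R\|k_n\|_{C^{0,\delta}(\{\sigma\le R\})}.
\]
Fix $R$ large. Then the $C^{0,\delta}$ norm of $k_n$ is bounded below on a unit ball centered in $\{\sigma\le R\}$, over some point $p_n\in B$. In the charts at $p_n$, a subsequence converges in $C^2_{loc}$ to a nonzero tensor $k$ on a model, by \eqref{in}. The tensor $e^{\delta\sigma}k$ is bounded in $C^{2,\delta}$, and $\Pi k_n\to\Pi k$ by dominated convergence. This contradicts Lemma \ref{liouville}.
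\end{proof}

\begin{lem}\label{commute}
As an operator from $\mathbb V^2$ to $C^{0,\delta}(B,\Lambda\cg)$,
\[
\Pi L-\Lambda^{-1}\cD\,\Pi=O(\Lambda^{-1/2}).
\]
\end{lem}

\begin{proof}
Work in the chart at $p$. By \eqref{in}, the coefficients of $L-L_p$ are $O(\Lambda^{-1/2})$ where $\sigma\le\sqrt\Lambda$. On the rest of the fiber, the integrands of $\Pi Lk$ and $\Pi L_pk$ are bounded by $\|k\|_2e^{-\delta\sigma}$ times a power of $\sigma$. That part contributes $O(\Lambda^{-1})\|k\|_2$. Finally $\Pi L_p=\Delta_x\Pi$, and the coefficients of $\Delta_x-\Lambda^{-1}\cD$ are $O(\Lambda^{-1})$.
\end{proof}

\begin{prop}\label{exist}
For all large $\Lambda$ there are $\xi\in C^\infty(B)$, $\mu\in\R$ and a smooth $k\in\mathbb V^2$ such that $G_\Lambda=\bar G+k$ and $V_\Lambda=\bar V+W(k)$ satisfy \eqref{steady}. They depend continuously on $\Lambda$, and
\[
\|k\|_2\le C\Lambda^{-5/6},\qquad\|\xi-\xi_0\|_{C^{1}(B,\cg)}+|\mu+\nu|\le C\Lambda^{-1/4}.
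\]
\end{prop}

\begin{proof}
Let $(\zeta,\mu)$ lie in the unit ball about $(\xi_0,-\nu)$ in $C^{2,\delta}(B,\cg)\times\R$, with $\int\zeta\,dv=0$. To keep the gauge smooth, we put
\[
\xi=e^{\cD/\Lambda}\zeta,\qquad b=\xi-\zeta .
\]
The heat semigroup is uniformly bounded on $C^{0,\delta}$ and on $C^{2,\delta}$ for times at most $1$. So $\xi$ is smooth and is bounded in $C^{2,\delta}(B,\cg)$. Since $b=\int_0^{1/\Lambda}e^{t\cD}\cD\zeta\,dt$, we have $b=O(\Lambda^{-1})$ in $C^{0,\delta}(B,\cg)$. By interpolation, $b=O(\Lambda^{-1/4})$ in $C^{1,\delta}(B,\cg)$. These bounds are linear in $\zeta$, so our convention on Lipschitz constants applies to the parameters $(\zeta,\mu)$.

Consider the equation
\begin{equation}\label{fixed}
\hat Lk=-\sE(\bar G,\bar V)-b\,\kappa g_F-Q(k).
\end{equation}
Near zero, $\|Q(k)-Q(k')\|_0\le C(\|k\|_2+\|k'\|_2)\|k-k'\|_2$. Both $\hat L$ and $Q$ are uniformly Lipschitz in the parameters. By Propositions \ref{error} and \ref{inverse} and the contraction principle, \eqref{fixed} has a unique solution in a small fixed ball of $\mathbb V^2$. It satisfies $k=O(\Lambda^{-5/6})$, including the Lipschitz bound. With $a=\Pi k-b$, equations \eqref{deturck} and \eqref{fixed} say that
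\begin{equation}\label{obstruction}
\sE\big(\bar G+k,\bar V+W(k)\big)=\sE(\bar G,\bar V)+Lk+Q(k)=a\,\kappa g_F .
\end{equation}

It remains to choose $(\zeta,\mu)$ so that $a=0$. Apply $\Pi$ to \eqref{obstruction}. By Proposition \ref{error}, Lemma \ref{commute}, and $\Pi Q(k)=O(\Lambda^{-5/3})$,
\[
a=\Lambda^{-1}T(\xi,\mu)+\Lambda^{-1}\cD(a+b)+O(\Lambda^{-4/3})\qquad\text{in the norm }|\cdot|_0 .
\]
Passing to the $C^{0,\delta}(B,\cg)$ norm costs a factor $\Lambda^{\delta/2}$. Moreover,
\[
T(\xi,\mu)+\cD b=T(\zeta,\mu)+\langle\cn\phi,\cn b\rangle-\tfrac12\langle\cn(\xi+\zeta),\cn b\rangle .
\]
Consequently
\[
T_\Lambda(\zeta,\mu):=(\Lambda-\cD)a=T(\zeta,\mu)+O(\Lambda^{-1/4})\qquad\text{in }C^{0,\delta}(B,\cg),
\]
and the error has Lipschitz constant $O(\Lambda^{-1/4})$.

Let $T'$ be the derivative in Lemma \ref{tip}. For large $\Lambda$, the map $\mathrm{id}-(T')^{-1}T_\Lambda$ is a contraction of a small fixed ball about $(\xi_0,-\nu)$. So $T_\Lambda$ has a unique zero in this ball, at distance at most $C\Lambda^{-1/4}$ from the center. At this zero $a=0$, because $\Lambda-\cD$ is injective.

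Now \eqref{obstruction} is a quasilinear elliptic equation for $k\in C^{2,\delta}$ with smooth coefficients, so $k$ is smooth. On a compact interval of values of $\Lambda$, our norms are uniformly equivalent and both contractions depend continuously on $\Lambda$. Hence so do their fixed points.
\end{proof}

The gauge does not by itself make $V_\Lambda$ a gradient. This follows from the next lemma.

\begin{lem}\label{gradient}
Let $(M,G,V)$ be a connected steady soliton, and let $D=\Delta+\nabla_V$. Suppose that $f$ is a smooth proper function, bounded below, with $Df\ge\frac12$. Suppose also that $Df\to1$, $|\nabla f|\to1$ and $|V-\nabla f|\to0$ at infinity. Then $V$ is a gradient.
\end{lem}

\begin{proof}
Write $\nabla_aV_b=R_{ab}+\omega_{ab}$, where $\omega$ is skew. The contracted Bianchi identity gives $\Delta V=-Rc(V)$, so $DV_b=V_a\omega_{ab}$. If $Du=1$, commuting derivatives gives $D\nabla_bu=\omega_{ab}\nabla_au$. Thus $Y=V-\nabla u$ satisfies $\langle DY,Y\rangle=0$, and
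\begin{equation}\label{sub}
D|Y|^2=2|\nabla Y|^2\ge0 .
\end{equation}

For large $R$, solve $Du_R=1$ on $\{f\le R\}$ with $u_R=R$ on the boundary. Let $C=\sup_M|Df-1|$ and $\epsilon_R=\sup_{f\ge R/2}|Df-1|$. Since $Df\ge\frac12$, the maximum principle gives $|u_R-f|\le2C(R-f)$. For large $R$ we have $De^{-f/2}\le0$ on $\{f\ge R/2\}$. A second comparison, on $\{R/2\le f\le R\}$, then gives
\[
|u_R-f|\le2\epsilon_R(R-f)+2CRe^{R/4}\big(e^{-f/2}-e^{-R/2}\big).
\]
Hence $|\nabla u_R-\nabla f|\le(2\epsilon_R+CRe^{-R/4})|\nabla f|$ on $\{f=R\}$. So the supremum of $|V-\nabla u_R|$ over $\{f=R\}$ tends to zero as $R\to\infty$. By \eqref{sub}, so does its supremum over $\{f\le R\}$. The one-form dual to $V$ is thus a locally uniform limit of exact forms. Its integral over every loop vanishes, so it is exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $(G_\Lambda,V_\Lambda)$ from Proposition \ref{exist}. The metric is uniformly equivalent to $G_\xi$, so it is complete. By \eqref{out}, $G_\Lambda-G^\ell$ decays exponentially in $C^2$, and $V_\Lambda-V^\ell$ decays exponentially in $C^1$. This gives \eqref{end}.

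By \eqref{far}, \eqref{Df} and the bound on $k$, the function $f$ satisfies the hypotheses of Lemma \ref{gradient}. Hence $V_\Lambda=\nabla h$. As $V_\Lambda$ is invariant, $Kh$ is constant, and it vanishes on $B_0$. So $h$ is invariant. At infinity $S\to0$ and $|\nabla h|\to1$, so $S+|\nabla h|^2=1$. Since $\partial_\tau h\to1$, the function $h$ attains its minimum, and there $S=1$.

Homothetic members of the family are isometric, because they have the same maximum scalar curvature. By \eqref{far}, \eqref{out} and \eqref{in}, $|S-\kappa|\le C\Lambda^{-1/2}$ on $E$. The isometry invariant
\[
I(\Lambda)=\int_E\max\big(S-\tfrac12,0\big)\,dv
\]
is therefore finite, continuous in $\Lambda$, and at least $c\Lambda^{d/2}$ for some $c>0$. It takes every sufficiently large value. Choosing one $\Lambda$ for each such value gives the required subfamily.
\end{proof}

\section{Geometric Properties}

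\begin{proof}[Proof of Theorem \ref{iff}]
Sufficiency is contained in Theorem \ref{main}. For necessity, let $(G,h)$ be a soliton as in the statement, with $h$ invariant. Chen \cite{Chen} proved that complete steady solitons have $S\ge0$, so $|\nabla h|\le1$. By \eqref{end}, $Rc(G_0)$ then differs from the $G_0$-Hessian of $h$ by $o(\tau^{-1})$. Formulas \eqref{conn} and \eqref{ric} hold for any $\cg$ and $\eta$. Evaluating on the $\check e_i$, we obtain
\begin{equation}\label{level}
\cn^2h=\check{Rc}-\tfrac12(\partial_\tau h)\,\cg+o(1),\qquad\tau S=\check S+o(1).
\end{equation}
Thus $\check S\ge0$, and $\cn^2h$ is bounded. As $B$ is closed, $\cn h$ is bounded too. The identity $S+|\nabla h|^2=1$ now shows that $\partial_\tau h$ converges uniformly to $1$ or to $-1$. Integrating the trace of the first equation in \eqref{level} over $B$ excludes $-1$. So $\cn^2h\to\check{Rc}-\frac12\cg$ uniformly. Hence $h(\tau,\cdot)$ minus its mean converges in $C^2(B)$ to a function $-\phi$ that satisfies \eqref{shrinker}.
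\end{proof}

The operator $H$ of \eqref{H} controls the geometry of the solitons for large $\Lambda$. For the trivial bundle it is Perelman's operator $-4\cD+\check S$.

\begin{prop}\label{geom}
The circle fibers of $G_\Lambda$ have length $2\pi\ell$ at infinity, where
\[
\ell=2-\frac\nu\Lambda+O(\Lambda^{-5/4}).
\]
As $\Lambda\to\infty$, the restriction of $\Lambda^{-1}G_\Lambda$ to $B_0$ converges uniformly to $\cg$. Up to additive constants, the restriction of $h$ to $B_0$ converges in $C^1$ to $2\log w$.
\end{prop}

\begin{proof}
The formula for $\ell$ follows from Proposition \ref{exist}. Along $B_0$ we have $\bar G=\Lambda\cg$ on $TB_0$ and $\bar V=\Lambda^{-1}\cn(\xi-\phi)$. The corrections $k$ and $W(k)$ have $\bar G$-norm $O(\Lambda^{-5/6})$. So on $B_0$, $dh=d(\xi-\phi)+O(\Lambda^{-1/3})$ in the $\cg$-norm. Finally, $\xi-\phi\to2\log w$ in $C^1$.
\end{proof}

If $B$ is K\"ahler-Einstein and $c_1(E)=qc_1(B)$, then $|\Omega|^2=q^2d/4$ and $\nu=\frac d2(1-q^2)$. This agrees with the value $\ell=2$ for the K\"ahler solitons on the canonical bundle.

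\begin{example}
Let $B$ be a blow-up of $\mathbb{CP}^2$ at $n$ general points, $3\le n\le8$, with its K\"ahler-Einstein metric \cite{Tian}. Suppose that $c_1(E)$ is not a multiple of $c_1(B)$. The self-dual part of the harmonic form $\Omega$ is a constant multiple of the K\"ahler form, and its anti-self-dual part $\Omega^-$ is nonzero.

If $|\Omega|$ were constant, $\Omega^-$ would be a symplectic form for the reversed orientation, for which $b^+=n>1$. By Taubes and Witten \cite{Tau,Wit}, no closed symplectic four-manifold with $b^+>1$ has a metric of positive scalar curvature. So $|\Omega|$ is not constant, and neither are $\psi$ and $w$. For large $\Lambda$, the potential $h$ is therefore not constant on $B_0$. These six-dimensional solitons cannot come from any ansatz in which $h$ depends only on the distance to the zero section.
\end{example}

\begin{cor}\label{plane}
The total space of every real vector bundle of rank two over a closed connected gradient shrinking soliton carries complete gradient steady solitons in uncountably many homothety classes.
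\end{cor}

\begin{proof}
An orientable bundle is a complex line bundle. Otherwise, pull the bundle back to the double cover of $B$ that orients it. The deck transformation $\iota$ acts freely on the total space, preserves $r$, and sends $K$ to $-K$. By uniqueness of harmonic representatives, $\iota^*\Omega=-\Omega$. Replacing $\eta$ by $\frac12(\eta-\iota^*\eta)$, we may assume that $\iota^*\eta=-\eta$.

Then $\iota$ preserves $G_0$, $V_0$ and $\xi_0$. Each later object in the construction is either explicit or the unique solution of an $\iota$-invariant problem. So $G_\Lambda$ and $V_\Lambda$ are $\iota$-invariant. The difference $\iota^*h-h$ is constant, and it is zero because $\iota$ is an involution. The solitons descend, and $I(\Lambda)/2$ distinguishes uncountably many of them.
\end{proof}

\begin{remark}
Our method requires $\Lambda$ to be large. Some restriction of this kind is to be expected: in the ansatz of \cite{Sto} with $|q|>1$, the solutions with small zero section are incomplete \cite{App,DeW}. For a general base we do not determine the optimal range of $\Lambda$. We also make no claim about global uniqueness or the sign of the Ricci curvature.
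\end{remark}

\section{Appendix: Curvature Computations}

\subsection*{The pair $(G_0,V_0)$}
Indices $i,j,l$ run from $2$ to $d+1$, and components of tensors on $B$ refer to the frame $\check e_i$. The frame $e_a$ is parallel along $e_0$. We have $\nabla_{e_1}e_0=\nabla_{e_1}e_1=0$ and
\begin{equation}\label{conn}
\begin{gathered}
\nabla_{e_i}e_0=\frac{e_i}{2\tau},\qquad\nabla_{e_i}e_1=\nabla_{e_1}e_i=\frac{\ell}{2\tau}\Omega_{ij}e_j,\\
\nabla_{e_i}e_j=\frac1\tau\cn_{\check e_i}\check e_j-\frac{\delta_{ij}}{2\tau}e_0-\frac\ell{2\tau}\Omega_{ij}e_1 .
\end{gathered}
\end{equation}
Thus on invariant tensors $\nabla_{e_0}=\partial_\tau$, while $\nabla_{e_1}$ and $\nabla_{e_i}-\tau^{-1/2}\cn_i$ are $\tau^{-1}$ times $\tau$-independent endomorphisms. It follows that $Rm=\tau^{-1}\check{Rm}$ and $\nabla V_0=\tau^{-1}(\frac12\cg-\cn^2\phi)$ as sections over $B$, up to terms of order $\frac32$. By \eqref{shrinker}, $\nabla V_0-Rc$ has order $\frac32$. This proves statements (1) and (2) in the proof of Proposition \ref{ends}.

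The submersion formulas \cite[Chapter 9]{Besse} give $R_{01}=R_{0i}=0$ and
\begin{equation}\label{ric}
\begin{gathered}
R_{00}=\frac d{4\tau^2},\qquad R_{11}=\frac{\ell^2|\Omega|^2}{4\tau^2},\qquad R_{1i}=\frac{\ell\,\cn_j\Omega_{ij}}{2\tau^{3/2}},\\
R_{ij}=\frac{\check R_{ij}}\tau-\frac{2\ell^2\Omega_{il}\Omega_{jl}+(d-2)\delta_{ij}}{4\tau^2}.
\end{gathered}
\end{equation}
The only nonzero components of $\Lie_{V_0}G_0$ are
\[
(00):\ \frac{2\phi}{\tau^2},\qquad(1i):\ \frac{\ell\,\Omega_{ij}\phi_j}{\tau^{3/2}},\qquad(ij):\ \frac{\delta_{ij}-2\phi_{ij}}\tau-\frac{\phi\,\delta_{ij}}{\tau^2}.
\]
In $\sE(G_0,V_0)$, the terms in $\tau^{-1}$ cancel by \eqref{shrinker}, and those in $\tau^{-3/2}$ cancel by \eqref{harm}. This proves statement (3).

\subsection*{The pair $(G_\xi,V_\xi)$}
Suppose first that the connection is flat. Then $G_\xi$ is locally the twisted product $4e^{-f}|dz|^2+\tau\cg$. Let $U$ be vertical, let $Y$ be lifted from $B$, and mark vertical and horizontal blocks by $F$ and $B$. Then
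\begin{align*}
Rc_F&=\frac\kappa2g_F-\frac d{\sqrt\tau}\nabla^F\nabla^F\sqrt\tau+\frac{\cD f-|\cn f|^2}{2\tau}\,g_F,\\
Rc(U,Y)&=\frac12UYf-\frac d{4\tau}U(\sigma)Y(f),\\
Rc_B&=\check{Rc}+\cn^2f-\frac12\cn f\otimes\cn f-\Big(\frac{\Delta_F\sigma}2+\frac{d-2}{4\tau}|\nabla^F\sigma|^2\Big)\cg,
\end{align*}
and
\begin{align*}
(\Lie_{V_\xi}G_\xi)_F&=\kappa g_F-\tau^{-1}\langle\cn(f-\phi),\cn f\rangle\,g_F,\\
(\Lie_{V_\xi}G_\xi)(U,Y)&=UYf-\tau^{-1}U(\sigma)Y(f-\phi),\\
(\Lie_{V_\xi}G_\xi)_B&=X(\sigma)\,\cg+2\cn^2(f-\phi).
\end{align*}
The terms $UYf$ cancel in $\sE$, so its mixed block has norm $O(\tau^{-3/2})$. Its horizontal block has norm $O(\tau^{-1})$. Its vertical block is
\begin{equation}\label{vert}
\frac{2d}{\sqrt\tau}\nabla^F\nabla^F\sqrt\tau-\frac{\Delta_\phi f}\tau\,g_F .
\end{equation}

For a general connection, let $K^\flat$ be the one-form dual to $K$, let $\check e^i$ be the coframe dual to $\check e_i$, and let $\odot$ be the symmetrized product. The submersion formulas add to $Rc$ the terms
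\[
\frac{|\Omega|^2}{4\tau^2}K^\flat\odot K^\flat-\frac{|K|^2}{2\tau}\Omega_{il}\Omega_{jl}\,\check e^i\odot\check e^j+\frac1\tau\big(\cn_j\Omega_{ij}-2\Omega_{ij}f_j\big)K^\flat\odot\check e^i .
\]
The Lie derivative gains the term $2K^\flat\odot\Omega(V_\xi,\cdot)$. All of these are smooth across $B_0$ and are $O(\tau^{-3/2})$, since $|K|\le2$. No formula above involves more than two derivatives of $\xi$. On $N$ we have $\tau=\Lambda+O(\log\Lambda)$. Therefore $\sE(G_\xi,V_\xi)=O(\Lambda^{-1})$ on $N$, and the trace of \eqref{vert} gives \eqref{Exi}.

\begin{thebibliography}{99}

\bibitem{And} M. T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006).

\bibitem{App} A. Appleton, \emph{A family of non-collapsed steady Ricci solitons in even dimensions greater or equal to four}, arXiv:1708.00161.

\bibitem{BC} R. H. Bamler and E. Chen, \emph{Degree theory for 4-dimensional asymptotically conical gradient expanding solitons}, arXiv:2305.03154.

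\bibitem{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Cao} H.-D. Cao, \emph{Existence of gradient K\"ahler-Ricci solitons}, in Elliptic and parabolic methods in geometry, A K Peters, 1996.

\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem{Chi} H. Chi, \emph{Infinitely many non-collapsed steady Ricci solitons on complex line bundles}, arXiv:2412.16907.

\bibitem{CD} R. J. Conlon and A. Deruelle, \emph{Steady gradient K\"ahler-Ricci solitons on crepant resolutions of Calabi-Yau cones}, arXiv:2006.03100.

\bibitem{DW} A. S. Dancer and M. Y. Wang, \emph{On Ricci solitons of cohomogeneity one}, Ann. Global Anal. Geom. 39 (2011).

\bibitem{DeW} Y. Deng and G. Wang, \emph{Classification of cohomogeneity one steady gradient Ricci solitons in dimensions four and five}, arXiv:2611.08206.

\bibitem{DZ} Y. Deng and X. Zhu, \emph{Classification of gradient steady Ricci solitons with linear curvature decay}, Sci. China Math. 63 (2020).

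\bibitem{Der} A. Deruelle, \emph{Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. 26 (2016).

\bibitem{ESSTT} R. Emparan, T. Shiromizu, R. Suzuki, K. Tanabe and T. Tanaka, \emph{Effective theory of black holes in the $1/D$ expansion}, J. High Energy Phys. 06 (2015), 159.

\bibitem{Ivey} T. Ivey, \emph{New examples of complete Ricci solitons}, Proc. Amer. Math. Soc. 122 (1994).

\bibitem{Law} M. B. Law, \emph{Uniqueness and stability of Appleton's solitons}, arXiv:2611.10444.

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem{Sto} M. Stolarski, \emph{Steady Ricci solitons on complex line bundles}, arXiv:1511.04087.

\bibitem{Tau} C. H. Taubes, \emph{The Seiberg-Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).

\bibitem{Tian} G. Tian, \emph{On Calabi's conjecture for complex surfaces with positive first Chern class}, Invent. Math. 101 (1990).

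\bibitem{Wink1} M. Wink, \emph{Cohomogeneity one Ricci solitons from Hopf fibrations}, arXiv:1706.09712.

\bibitem{Wink2} M. Wink, \emph{Complete Ricci solitons via estimates on the soliton potential}, arXiv:1710.11108.

\bibitem{Wit} E. Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994).

\end{thebibliography}

\end{document}
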